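\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\lm}{\lambda}
\newcommand{\id}{{\rm id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cf}{\emph{cf.}}
\newcommand{\ie}{\emph{i.e.}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
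\numberwithin{equation}{section}

\begin{document}

\title[Convergence of spectra of non-normal polynomials]{On the convergence of spectra of non-normal polynomials in Gaussian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spectrum of an arbitrary polynomial in independent GUE matrices converges almost surely, in Hausdorff distance, to the spectrum of the same polynomial in free semicircular operators. For selfadjoint polynomials this is a theorem of Haagerup and Thorbj{\o}rnsen. The main step is to show that the support of the Brown measure of the limiting operator is its whole spectrum. For this we adapt the argument of B\"ogli and Siegl on open sets with constant resolvent norm. We also prove that the eigenvalue distribution converges to the Brown measure. Matrix coefficients are allowed, and polynomials in Ginibre matrices and their adjoints are included.
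\end{abstract}

\maketitle

\section{Introduction}

For a polynomial $p$ in $d$ non-commuting variables with coefficients in $M_m(\C)$, let
\begin{equation}\label{eq.def.T}
T_N:=p(X_1^N,\dots,X_d^N),\qquad T:=p(s_1,\dots,s_d),
\end{equation}
where the $X_j^N$ are independent $N\times N$ matrices from the Gaussian unitary ensemble (GUE) and the $s_j$ are free semicircular operators in a von Neumann algebra with trace $\tau$. The role of the eigenvalue distribution of $T$ is played by its Brown measure
\begin{equation}\label{eq.def.Brown}
\mu_T:=\frac{1}{2\pi m}\,\Delta_\lm\,(\Tr\otimes\tau)(\log|T-\lm|),
\end{equation}
a probability measure with $\supp\mu_T\subset\sigma(T)$, \cf~\cite{Brown}. This paper answers the question whether, almost surely and in Hausdorff distance,
\begin{equation}\label{eq.question}
\lim_{N\to\infty}\sigma(T_N)=\sigma(T).
\end{equation}

For selfadjoint $p$, \eqref{eq.question} is contained in the strong convergence theorem of Haagerup and Thorbj{\o}rnsen~\cite{HT}. For general $p$, their theorem gives the convergence of resolvent norms and thus excludes eigenvalues far from $\sigma(T)$. It does not show that every point of $\sigma(T)$ attracts eigenvalues, because the spectrum is only upper semicontinuous. An approach through the Brown measure meets two problems.

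The first is the conjecture that the eigenvalue distribution of $T_N$ converges to $\mu_T$, \cf~\cite{BSS}. Convergence holds after the addition of a small Gaussian noise, \cf~\cite{Sniady}. Without noise, it is known for particular models such as the circular law, \cf~\cite{TV}, and for quadratic polynomials in Ginibre matrices by the work of Cook, Guionnet and Husson~\cite{CGH}. The preprint~\cite{Han} treats polynomials of arbitrary degree in Ginibre matrices (without their adjoints).

The second problem is whether $\supp\mu_T=\sigma(T)$. This is false for general elements of the $C^*$-algebra generated by the $s_j$, \cf~Example~\ref{ex.annulus}. Equality has been studied in models where the Brown measure can be analysed directly, namely for $R$-diagonal operators, \cf~\cite{HL}, and for deformations of circular and related operators, \cf~\cite{BL,AK,HH}. For polynomials in semicircular operators, Miyagawa~\cite{Miyagawa} showed that a square integrable resolvent is bounded. To the best of our knowledge, both the equality $\supp\mu_T=\sigma(T)$ and \eqref{eq.question} have been open for general $p$.

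Our first main result, Theorem~\ref{thm.conv}, states that \eqref{eq.question} and the convergence to the Brown measure hold for every $p$. It relies on the second main result, Theorem~\ref{thm.support}, which states that $\supp\mu_T=\sigma(T)$ for every $p$.

The idea behind Theorem~\ref{thm.support} comes from B\"ogli and Siegl \cite[Thm.~3.2]{BS}. They observe that if the resolvent norm, a subharmonic function, is constant on an open set, then the derivative of the resolvent is small on almost norming vectors. The same vectors can therefore be used at other values of the spectral parameter, and this can be played against global information on the operator. We apply this scheme inside the spectrum. The subharmonic function is now the potential in \eqref{eq.def.Brown}, constancy is replaced by harmonicity, and the almost norming vectors are replaced by a smoothed projection onto the approximate kernel of $T-\lm$. On an open subset of $\sigma(T)$ without Brown measure, the derivative of this projection is so small that the approximate kernels at neighbouring points must overlap. On the other hand, the free structure allows such an overlap only for finitely many neighbours of a given point, \cf~Lemma~\ref{lem.overlap}.

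The convergence to the Brown measure is proved without an estimate of the smallest singular value. After linearisation, a suitable choice of the last $o(N/\log N)$ rows and columns of the matrices $X^N_j$ can imitate any perturbation of somewhat smaller rank, in particular one that removes all small singular values. Anti-concentration then shows that the random choice of these rows and columns gives a determinant which is smaller by at most a factor ${\rm e}^{o(N)}$.

We use the following notation. The spectrum and resolvent set are $\sigma(\cdot)$ and $\rho(\cdot)$, and $B_r(\lm)$ is the open disc of radius $r$ centred at $\lm$. The trace $\Tr$ is not normalised. A \emph{tuple} is a $d$-tuple of square matrices of equal size; it is \emph{irreducible} if its members have no non-trivial common invariant subspace. For a word $w=j_1\dots j_k$ in the letters $1,\dots,d$, we put $|w|:=k$ and $B_w:=B_{j_1}\cdots B_{j_k}$. The letters $c$ and $K$ denote positive constants that may change from line to line.

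\section{Convergence of spectra}\label{sec:conv}

Let $\F$ be the full Fock space, \ie~the Hilbert space with orthonormal basis $\{e_w\}_w$ indexed by all words, and let $\ell_je_w:=e_{jw}$, so that $\ell_j^*\ell_k=\delta_{jk}I$. We realise the semicircular operators as $s_j:=\ell_j+\ell_j^*$. They generate a von Neumann algebra $\M$ on which $\tau:=\langle\,\cdot\,e_\emptyset,e_\emptyset\rangle$ is a faithful normal trace. On $M_n(\M)$ we write $\tau_n:=\Tr\otimes\tau$ and $\|Y\|_2^2:=\tau_n(Y^*Y)$. As $M_n(\M)$ is finite, its left invertible elements are invertible.

The matrices $X_1^N,\dots,X_d^N$ are independent and Hermitian, each with density proportional to $\exp(-\frac N2\Tr X^2)$. Nothing is assumed about the joint law for different~$N$. We denote the Hausdorff distance by $d_{\rm H}$. For a bounded operator $S$ and $\varepsilon\geq0$, the closed $\varepsilon$-pseudospectrum is
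\[
\Sigma_\varepsilon(S):=\big\{\lm\in\C:\ \|(S-\lm)^{-1}\|^{-1}\leq\varepsilon\big\},
\]
where $\|(S-\lm)^{-1}\|^{-1}:=0$ on $\sigma(S)$. Thus $\Sigma_0(S)=\sigma(S)$.

The proof of the next theorem is given in Section~\ref{sec:proof}.

\begin{theorem}\label{thm.conv}
Let $p$ be any polynomial in $d$ non-commuting variables with coefficients in $M_m(\C)$, and let $T_N$, $T$ be as in \eqref{eq.def.T}. Then, almost surely, as $N\to\infty$,
\begin{enumerate}[label=\rm{\roman*)}]
\item the normalised eigenvalue counting measure of $T_N$ converges weakly to $\mu_T$;
\item $d_{\rm H}\big(\sigma(T_N),\sigma(T)\big)\to0$;
\item $d_{\rm H}\big(\Sigma_{\varepsilon_N}(T_N),\Sigma_\varepsilon(T)\big)\to0$ whenever $0\leq\varepsilon_N\to\varepsilon\in[0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The matrix $(X_1^N+\ii X_2^N)/\sqrt2$ is a complex Ginibre matrix. Hence Theorem~\ref{thm.conv} covers all polynomials in independent Ginibre matrices and their adjoints. By claim i) and Theorem~\ref{thm.support}, every open set that meets $\sigma(T)$ eventually contains a positive proportion of the eigenvalues of $T_N$.
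\end{remark}

Both main results are proved for pencils, \ie~polynomials $L(x)=A_0+\sum_{j=1}^dA_jx_j$ with $A_j\in M_n(\C)$. They are evaluated as $L(X)=A_0\otimes I+\sum_jA_j\otimes X_j$. The reduction is Higman's linearisation. Repeated use of the identity
\[
\begin{pmatrix}f&-a\\ b&1\end{pmatrix}
=\begin{pmatrix}I&-a\\0&1\end{pmatrix}
\begin{pmatrix}f+ab&0\\0&1\end{pmatrix}
\begin{pmatrix}I&0\\ b&1\end{pmatrix},
\]
with a column $a$ and a row $b$, yields $A_0,\dots,A_d\in M_n(\C)$ and triangular polynomial matrices $V_1,V_2$ with unit diagonal such that, with $E:=\diag(I_m,0)$,
\begin{equation}\label{eq.lin}
L_\lm(x):=A_0-\lm E+\sum_{j=1}^dA_jx_j=V_1(x)\,\diag\big(p(x)-\lm,\,I\big)\,V_2(x),\quad\lm\in\C.
\end{equation}
So $\det L_\lm(X)=\det(p(X)-\lm)$ for every tuple $X$, and $L_\lm(s)$ is invertible exactly for $\lm\in\rho(T)$. The Fuglede--Kadison determinant $\exp\tau_n(\log|\cdot|)$ is multiplicative, and for a block triangular operator it is the product of the determinants of the diagonal blocks, \cf~\cite{Brown}. Therefore
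\begin{equation}\label{eq.lin.det}
\tau_n(\log|L_\lm(s)|)=\tau_m(\log|T-\lm|).
\end{equation}
By \cite{Brown}, this is a subharmonic function of $\lm$.

\section{Open sets without Brown measure}\label{sec:support}

\begin{theorem}\label{thm.support}
Let $T$ be as in \eqref{eq.def.T}. If $U\subset\C$ is open and $\mu_T(U)=0$, then $U\subset\rho(T)$. In other words, $\supp\mu_T=\sigma(T)$.
\end{theorem}

We begin with a general pencil $L(x)=A_0+\sum_jA_jx_j$ of size $n$ and its Hermitisation
\[
H(x):=a_0+\sum_{j=1}^da_jx_j,\qquad a_j:=\begin{pmatrix}0&A_j\\A_j^*&0\end{pmatrix}.
\]
We abbreviate $L:=L(s)$ and $H:=H(s)$. Let $\nu$ be the common spectral distribution of $|L|$ and $|L^*|$ with respect to $\tau_n$. For $\eta>0$ define
\begin{gather*}
Q_\eta:=\eta^2(L^*L+\eta^2)^{-1},\quad \widetilde Q_\eta:=\eta^2(LL^*+\eta^2)^{-1},\quad R_\eta:=(L^*L+\eta^2)^{-1}L^*,\\
\varphi_\eta:=\tau_n(Q_\eta),\qquad \Phi_\eta:=\tau_n\big(\log(L^*L+\eta^2)\big),
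\end{gather*}
and put $\Phi_0:=2\tau_n(\log|L|)=\lim_{\eta\downarrow0}\Phi_\eta$. The operator $Q_\eta$ is the smoothed projection onto the approximate kernel of $L$. We have
\begin{equation}\label{eq.blocks}
(\ii\eta-H)^{-1}=\begin{pmatrix}\widetilde Q_\eta/(\ii\eta)&-R_\eta^*\\-R_\eta&Q_\eta/(\ii\eta)\end{pmatrix},\qquad
\partial_\eta\Phi_\eta=\frac{2\varphi_\eta}{\eta}=\ii\,\tau_{2n}\big((\ii\eta-H)^{-1}\big).
\end{equation}
If $\Phi_0>-\infty$, then $\nu(\{0\})=0$, so $\varphi_\eta$ decreases to $0$ as $\eta\downarrow0$.

The matrix $G:=(\id\otimes\tau)((\ii\eta-H)^{-1})$ satisfies the Dyson equation
\begin{equation}\label{eq.Dyson}
G^{-1}=\ii\eta-a_0-\sum_{j=1}^da_jGa_j,\qquad\Im G<0,
\end{equation}
\cf~\cite{Lehner}, \cite[Sec.~5]{HT}, and it is the only solution, \cf~\cite[Thm.~2.1]{HRS}. Hence $G$ and $\varphi_\eta$ are semialgebraic functions of $(A_0,\dots,A_d,\eta)$. We use the following standard facts, \cf~\cite[Ch.~2]{BCR}. Sets and functions obtained from semialgebraic ones by first-order formulas, for instance by suprema, are semialgebraic. A semialgebraic set with empty interior, such as the graph of a semialgebraic function, lies in the zero set of a non-zero polynomial. A semialgebraic function of $\eta>0$ either vanishes for small $\eta$ or is asymptotic to a non-zero multiple of a rational power of $\eta$ as $\eta\downarrow0$.

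The coefficients $Y_w\in M_n(\C)$ of $Y\in M_n(\M)$ are defined by $Y(v\otimes e_\emptyset)=\sum_wY_wv\otimes e_w$, $v\in\C^n$. For each word $w$ there is a polynomial $W_w$ in $s_1,\dots,s_d$ with $W_we_\emptyset=e_w$, and $Y_w=(\id\otimes\tau)((I\otimes W_w^*)Y)$. Consequently,
\begin{equation}\label{eq.coeff}
\tau_n(Z^*Y)=\sum_w\Tr\big((Z_w)^*Y_w\big),\qquad \|Y_w\|\leq\|W_w\|\,\tau_n(Y)\quad\text{if }Y\geq0.
\end{equation}

Finally, for tuples $C$ and $X$, not necessarily of the same size, we put
\[
D_C(X):=\det\Big(\Big(I+\sum_jC_j^2\Big)\otimes I-\sum_jC_j\otimes X_j\Big).
\]
This is unchanged by a joint similarity of the $C_j$. If the $C_j$ are block triangular, it is the product of the corresponding expressions for the diagonal blocks.

The factorisation in the next proof goes back to Lehner~\cite{Lehner}.

\begin{lemma}\label{lem.Dyson}
Let $\eta>0$ and $B_j:=Ga_j$, $j=1,\dots,d$. Then
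\begin{enumerate}[label=\rm{\roman*)}]
\item $B$ is jointly similar to a tuple $C=C(\eta)$ with $\|\sum_jC_j^*C_j\|<1$, and $C(\eta)$ has a limit as $\eta\downarrow0$;
\item the coefficient of $(\ii\eta-H)^{-1}$ at the word $w$ is $B_wG$;
\item for every tuple $X$ of complex $k\times k$ matrices,
\begin{equation}\label{eq.det.bound}
|\det(\ii\eta-H(X))|\leq{\rm e}^{k(\Phi_\eta+n)}\,|D_{C(\eta)}(X)|;
\end{equation}
\item if $A_0$ is invertible, then $\Phi_0>-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim i): Let $\Gamma:=\Im(G^{-1})$. Then $\Im G=-G^*\Gamma G$, so $\Gamma>0$, and the imaginary part of \eqref{eq.Dyson} reads $\Gamma=\eta+\sum_jB_j^*\Gamma B_j$. Thus $C_j:=\Gamma^{1/2}B_j\Gamma^{-1/2}$ satisfy $\sum_jC_j^*C_j=I-\eta\Gamma^{-1}$. The function $C(\eta)$ is bounded and semialgebraic, so it has a limit.

Claim ii): By \eqref{eq.Dyson} and $\ell_j^*\ell_k=\delta_{jk}I$,
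\begin{equation}\label{eq.factor}
\begin{aligned}
(G\otimes I)(\ii\eta-H)&=\Big(I+\sum_jB_j^2\Big)\otimes I-\sum_jB_j\otimes s_j\\
&=\Big(I-\sum_jB_j\otimes\ell_j^*\Big)\Big(I-\sum_jB_j\otimes\ell_j\Big).
\end{aligned}
\end{equation}
Since $\|\sum_jC_j\otimes\ell_j\|^2=\|\sum_jC_j^*C_j\|<1$, the series $\sum_wB_wGv\otimes e_w$ converges for $v\in\C^{2n}$. The right factor in \eqref{eq.factor} maps it to $Gv\otimes e_\emptyset$, and the left factor fixes this vector. So $\ii\eta-H$ maps the series to $v\otimes e_\emptyset$.

Claim iii): We differentiate \eqref{eq.Dyson} in $\eta$, multiply by $G$ and take the trace. With \eqref{eq.blocks}, this gives
\[
-\Tr(G^{-1}G')+\sum_j\Tr(G'a_jGa_j)=\ii\Tr G=\partial_\eta\Phi_\eta.
\]
It follows that
\[
-\log|\det G|+\frac12\Re\sum_j\Tr C_j^2=\Phi_\eta,
\]
because both sides have the same derivative and equal $2n\log\eta+o(1)$ as $\eta\to\infty$. Since $|\sum_j\Tr C_j^2|\leq\sum_j\Tr C_j^*C_j\leq2n$, we get $|\det G|^{-1}\leq{\rm e}^{\Phi_\eta+n}$. The first equality in \eqref{eq.factor} remains true with $X$ in place of $s$, so $(\det G)^k\det(\ii\eta-H(X))=D_C(X)$. This proves \eqref{eq.det.bound}.

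Claim iv): Take $k=1$ and $X=0$ in \eqref{eq.det.bound}. The left side is at least $|\det A_0|^2$ and $D_{C(\eta)}(0)$ is bounded.
\end{proof}

The next criterion is essentially due to Miyagawa~\cite{Miyagawa}; we include a proof. Put
\begin{equation}\label{eq.def.h}
h:=\int t^{-2}\dd\nu(t)=\sup_{\eta>0}\eta^{-2}\varphi_\eta\in(0,\infty].
\end{equation}

\begin{lemma}\label{lem.L2}
The operator $L$ is invertible if and only if $h<\infty$.
\end{lemma}

\begin{proof}
Only sufficiency needs a proof. If $h<\infty$, then by dominated convergence $R_\eta$ is Cauchy in $\|\cdot\|_2$ as $\eta\downarrow0$. Let $f_\eta\in\F$ be a fixed matrix entry of $R_\eta$ applied to $e_\emptyset$, and let $f:=\lim f_\eta$. By \eqref{eq.blocks} and Lemma~\ref{lem.Dyson}~ii), $f_\eta=\sum_w\langle B_wGv,v'\rangle e_w$ with some $v,v'\in\C^{2n}$. Applying $\ell_j^*$ replaces $v'$ by $B_j^*v'$. So any $2n+1$ of the vectors $(\ell_w)^*f_\eta$ are linearly dependent, and this property passes to the limit. Hence $f$ lies in a finite-dimensional subspace $\mathcal V\subset\F$ that is invariant under all $\ell_j^*$.

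Let $\Pi_k$ be the projection onto the closed span of $\{e_w:|w|\geq k\}$. Choose $k$ such that $\|\Pi_kg\|\leq\|g\|/2$ for all $g\in\mathcal V$. Then, for every $l$,
\[
\|\Pi_{k+l}f\|^2=\sum_{|w|=l}\|\Pi_k(\ell_w)^*f\|^2\leq\frac14\|\Pi_lf\|^2,
\]
so $\|\Pi_lf\|$ decays exponentially. Bo\.zejko's inequality, \cf~\cite[Thm.~5.3.4]{BiS}, states that
\[
\Big\|\sum_{|w|=l}c_wW_w\Big\|\leq(l+1)\Big(\sum_{|w|=l}|c_w|^2\Big)^{1/2},\qquad c_w\in\C.
\]
It shows that $f\in\M e_\emptyset$. Thus $R_\eta$ converges in $\|\cdot\|_2$ to some $R\in M_n(\M)$. Since $R_\eta L=I-Q_\eta$ and $\|Q_\eta\|_2^2\leq\eta^2h$, we obtain $RL=I$.
\end{proof}

Claim i) of the following lemma is familiar from the theory of finitely correlated states, \cf~\cite{FNW}.

\begin{lemma}\label{lem.rigid}
Let $C$, $C'$ be irreducible tuples with $\sum_jC_j^*C_j\leq I$ and $\sum_jC_j'^*C_j'\leq I$. If $Y=\sum_jC_j'^*YC_j$ for some matrix $Y\neq0$, then
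\begin{enumerate}[label=\rm{\roman*)}]
\item $C$ and $C'$ are unitarily equivalent and $\sum_jC_j^*C_j=I$;
\item $D_C(X)=0$ for some tuple $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim i): We may assume $\|Y\|=1$. The column operator $\mathbf C':v\mapsto(C_j'v)_j$ is a contraction, and $Yv=\mathbf C'^*u$ with $u:=(YC_jv)_j$. For $v$ in the non-zero subspace $\ker(I-Y^*Y)$,
\[
\|v\|^2=\|\mathbf C'^*u\|^2\leq\sum_j\|YC_jv\|^2\leq\sum_j\|C_jv\|^2\leq\|v\|^2,
\]
so equality holds throughout. The second inequality then shows that $\ker(I-Y^*Y)$ is invariant under $C$, hence is the whole space. The third gives $\sum_jC_j^*C_j=I$. The first gives $u=\mathbf C'\mathbf C'^*u$, \ie~$YC_j=C_j'Y$. The range of the isometry $Y$ is therefore invariant under $C'$, and $Y$ is unitary.

Claim ii): Assume that $D_C$ has no zero. Taking $X=0$, we see that $J:=I+\sum_jC_j^2$ is invertible. Put $Z_j:=J^{-1}C_j$. Taking $X_j=z\overline{Z_j}$, $z\in\C$, we see that $\sum_jZ_j\otimes\overline{Z_j}$ is nilpotent. This is the matrix of the map $Y'\mapsto\sum_jZ_jY'Z_j^*$, so $\sum_{|w|=k}Z_wZ_w^*=0$ for some $k$. Hence $\sum_jZ_j\otimes s_j$ is nilpotent and
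\[
J\otimes I-\sum_jC_j\otimes s_j=\Big(I-\sum_jC_j\otimes\ell_j^*\Big)(I-S),\qquad S:=\sum_jC_j\otimes\ell_j,
\]
is invertible. In particular, $I-S$ is bounded below. But $S$ is an isometry by claim~i), and it is not surjective, so $1$ is an approximate eigenvalue of $S$. This is a contradiction.
\end{proof}

We now apply these lemmas to the pencils $L_\lm$ from \eqref{eq.lin} and indicate the dependence on $\lm$ by writing $Q_\eta(\lm)$, $\varphi_\eta(\lm)$, $H_\lm$, and so on.

\begin{lemma}\label{lem.overlap}
For every $\lm\in\C$ there is a finite set $F_\lm\subset\C$ such that, for each $\lm'\notin F_\lm$,
\[
\tau_n\big(Q_\eta(\lm')Q_\eta(\lm)\big)=\mathcal O\big(\varphi_\eta(\lm')\,\varphi_\eta(\lm)\big),\qquad\eta\downarrow0.
\]
\end{lemma}

\begin{proof}
Primes refer to the point $\lm'$. By \eqref{eq.coeff}, the left side is the absolutely convergent sum of the numbers
\[
b_k:=\sum_{|w|=k}\Tr\big((Q_\eta(\lm')_w)^*\,Q_\eta(\lm)_w\big),\qquad k\geq0,
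\]
and $|b_k|\leq K_k\,\varphi_\eta(\lm')\varphi_\eta(\lm)$ with $K_k$ independent of $\eta$. Let $\iota:\C^n\to\C^{2n}$ be the inclusion of the second summand, and let $\mathcal E(Y):=\sum_jB_j'^*YB_j$. By \eqref{eq.blocks} and Lemma~\ref{lem.Dyson}~ii),
\[
b_k=\eta^2\Tr\big(\iota^*G'^*\,\mathcal E^k(\iota\iota^*)\,G\iota\big).
\]
If $\chi_\eta(z)=\sum_{i=0}^{4n^2}\chi_{\eta,i}z^i$ is the characteristic polynomial of $\mathcal E$, then $\sum_i\chi_{\eta,i}b_{k+i}=0$ for all $k\geq0$. Summation over $k$ gives
\begin{equation}\label{eq.recurrence}
\chi_\eta(1)\sum_{k=0}^\infty b_k=\sum_{i=0}^{4n^2}\chi_{\eta,i}\sum_{k<i}b_k.
\end{equation}

Let $C$ and $C'$ be the limits from Lemma~\ref{lem.Dyson}~i) at $\lm$ and $\lm'$. The map $\mathcal E$ is similar to $Y\mapsto\sum_jC_j'(\eta)^*YC_j(\eta)$. So $\chi_\eta$ converges to the characteristic polynomial of $\mathcal E_0:Y\mapsto\sum_jC_j'^*YC_j$. By \eqref{eq.recurrence}, it suffices to show that $1\in\sigma(\mathcal E_0)$ only for finitely many $\lm'$.

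Choose orthonormal bases in which $C$ and $C'$ are block triangular with irreducible diagonal blocks $C^{(a)}$ and $C'^{(b)}$. These blocks inherit the inequalities assumed in Lemma~\ref{lem.rigid}. For each $a$ such that $D_{C^{(a)}}$ has a zero, fix one zero $X^{(a)}$, and let $X^{(a)*}$ be the tuple of its adjoints. Define
\[
F_\lm:=\bigcup_a\Big(\sigma\big(p(X^{(a)})\big)\cup\sigma\big(p(X^{(a)*})\big)\Big).
\]
This finite set does not depend on $\lm'$.

Suppose that $1\in\sigma(\mathcal E_0)$. The map $\mathcal E_0$ is block triangular, with one diagonal block for each pair $(C^{(a)},C'^{(b)})$, so Lemma~\ref{lem.rigid} applies to one of the pairs. For this pair, $X:=X^{(a)}$ is defined and $D_{C'^{(b)}}(X)=D_{C^{(a)}}(X)=0$. Hence $D_{C'}(X)=0$. As $\Phi_\eta(\lm')$ is bounded above for $\eta\leq1$, the limit $\eta\downarrow0$ in \eqref{eq.det.bound} shows that
\[
H_{\lm'}(X)=\begin{pmatrix}0&L_{\lm'}(X)\\L_{\lm'}(X^*)^*&0\end{pmatrix}
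\]
is singular. By \eqref{eq.lin}, $\lm'\in F_\lm$.
\end{proof}

The last lemma bounds the derivative of the approximate kernel by the Laplacian of the potential. It takes over the role that complex uniform convexity plays in the proof of \cite[Thm.~3.2]{BS}.

\begin{lemma}\label{lem.gradient}
For all $\eta>0$ and $\lm\in\C$, we have $\|\nabla_\lm Q_\eta(\lm)\|_2^2\leq\Delta_\lm\Phi_\eta(\lm)$.
\end{lemma}

\begin{proof}
We omit $\eta$ and $\lm$ from the notation, and $\partial$, $\bar\partial$ are the Wirtinger derivatives in $\lm$. From $\partial L=-E$ and $\bar\partial L=0$ we get $\partial\Phi=-\tau_n(RE)$ and
\[
\bar\partial R=(L^*L+\eta^2)^{-1}E\,(LR-I)=-\eta^{-2}QE\widetilde Q,\qquad \partial Q=\eta^{-2}L^*\widetilde QEQ.
\]
Since $\widetilde QLL^*\widetilde Q\leq\eta^2\widetilde Q$ and $Q^2\leq Q$,
\[
\|\partial Q\|_2^2\leq\eta^{-2}\tau_n(QE\widetilde QEQ)\leq\eta^{-2}\tau_n(QE\widetilde QE)=\bar\partial\partial\Phi.
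\]
Finally, $\bar\partial Q=(\partial Q)^*$, so $\|\nabla Q\|_2^2=4\|\partial Q\|_2^2$, and $\Delta=4\bar\partial\partial$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm.support}}]
By \eqref{eq.def.Brown} and \eqref{eq.lin.det}, the subharmonic function $\Phi_0$ is harmonic, and in particular finite, on $U$. Hence $u_\eta:=\Phi_\eta-\Phi_0\geq0$ is smooth on $U$, and Lemma~\ref{lem.gradient} gives
\begin{equation}\label{eq.grad.u}
\|\nabla Q_\eta\|_2^2\leq\Delta u_\eta\quad\text{on }U.
\end{equation}
We proceed in two steps.

Step a): \emph{The set $U\cap\sigma(T)$ has empty interior.} Assume that it contains an open disc $U_0$. For $\lm\in U_0$, the function $\varphi_\eta(\lm)$ is asymptotic to a positive multiple of $\eta^{\alpha}$ with a rational $\alpha=\alpha(\lm)$. Here $\alpha>0$ because $\Phi_0(\lm)>-\infty$, and $\alpha<2$ by Lemma~\ref{lem.L2}. So each $\lm\in U_0$ satisfies, for some rational $\alpha\in(0,2)$ and some $K_0\in\N$,
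\begin{equation}\label{eq.power}
K_0^{-1}\eta^\alpha\leq\varphi_\eta(\lm)\leq K_0\eta^\alpha,\qquad0<\eta\leq1.
\end{equation}
For fixed $\alpha$ and $K_0$ this is a closed condition on $\lm$. By Baire's theorem, we may shrink $U_0$ so that \eqref{eq.power} holds on $U_0$ with a single pair $(\alpha,K_0)$. Integrating the second formula in \eqref{eq.blocks}, we get $u_\eta\leq2K_0\eta^\alpha/\alpha$ on $U_0$.

For $b\geq1$, splitting the integral $\varphi_\eta=\int\eta^2(t^2+\eta^2)^{-1}\dd\nu(t)$ at $t=b\eta$ gives
\[
\varphi_\eta\leq\nu([0,b\eta])+2b^{-2}\varphi_{b\eta}.
\]
Since $\alpha<2$, we can fix $b$ so large that \eqref{eq.power} implies $\nu([0,b\eta])\geq\eta^\alpha/(2K_0)$ for $\eta\leq1/b$. Moreover, $(1+b^2)^{-2}\nu([0,b\eta])\leq\|Q_\eta\|_2^2\leq\varphi_\eta$. Thus $\xi_\eta:=\eta^{-\alpha/2}Q_\eta$ satisfies, with some $c_0>0$,
\begin{equation}\label{eq.xi}
c_0\leq\|\xi_\eta(\lm)\|_2^2\leq K_0,\qquad\lm\in U_0,\quad\eta\leq1/b.
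\end{equation}

Fix a closed square $S_0\subset U_0$ and a smooth function $\psi\geq0$ with compact support in $U_0$ that equals $1$ on $S_0$. By \eqref{eq.grad.u},
\begin{equation}\label{eq.energy}
\int_{S_0}\|\nabla\xi_\eta\|_2^2\leq\eta^{-\alpha}\int u_\eta\,\Delta\psi\leq K,\qquad\eta\leq1.
\end{equation}
On the other hand, let $S\subset S_0$ be any square, and let $\delta$ be its side length. The Poincar\'e inequality, applied in each coordinate of the Hilbert space with norm $\|\cdot\|_2$, gives
\[
\frac{\delta^2}{\pi^2}\int_S\|\nabla\xi_\eta\|_2^2\geq\int_S\|\xi_\eta\|_2^2-\frac1{\delta^2}\int_S\int_S\tau_n\big(\xi_\eta(\lm')\xi_\eta(\lm)\big)\dd\lm'\dd\lm,
\]
where all integrals are with respect to area. For $\lm'\notin F_\lm$, the last integrand is $\mathcal O(\eta^\alpha)$ by Lemma~\ref{lem.overlap} and \eqref{eq.power}. It is bounded by $K_0$, so the double integral tends to $0$ as $\eta\downarrow0$. With \eqref{eq.xi} we obtain
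\[
\liminf_{\eta\downarrow0}\int_S\|\nabla\xi_\eta\|_2^2\geq\pi^2c_0.
\]
The right side does not depend on $S$. Dividing $S_0$ into sufficiently many squares, we contradict \eqref{eq.energy}.

Step b): \emph{The set $U\cap\sigma(T)$ is empty.} Let $\lm_0\in U$ and choose $U_0:=B_r(\lm_0)$ with closure in $U$. By \eqref{eq.def.h} and Lemma~\ref{lem.L2}, the set $\sigma(T)=\{h=\infty\}$ is semialgebraic. By step a), $\sigma(T)\cap U_0$ has area zero. On $\rho(T)$, the semialgebraic function $h$ satisfies an equation $\sum_{i=0}^kg_i(\lm)h(\lm)^i=0$, where the $g_i$ are polynomials in $\Re\lm$, $\Im\lm$ and $g_k\not\equiv0$. Here $k\geq1$ because $\rho(T)$ is open and non-empty. Cauchy's bound for roots gives $h\leq K/|g_k|$ almost everywhere on $U_0$. Small negative powers of a non-zero polynomial are locally integrable, so $\int_{U_0}h^q<\infty$ for some $q\in(0,1)$.

The functions
\[
v_\eta:=\eta^{-2}u_\eta=\eta^{-2}\int\log(1+\eta^2t^{-2})\dd\nu(t)
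\]
are positive, subharmonic on $U$ by \eqref{eq.grad.u}, and increase to $h$ as $\eta\downarrow0$. We use a classical argument for small exponents in the mean value inequality. Let $\lm_1\in U_0$ maximise $\dist(\lm,\partial U_0)^2v_\eta(\lm)^q$, and let $2r_1:=\dist(\lm_1,\partial U_0)$. On $B_{r_1}(\lm_1)$ we have $v_\eta\leq4^{1/q}v_\eta(\lm_1)$, hence
\[
\pi r_1^2\,v_\eta(\lm_1)\leq\int_{B_{r_1}(\lm_1)}v_\eta\leq\big(4^{1/q}v_\eta(\lm_1)\big)^{1-q}\int_{U_0}h^q.
\]
So $r^2v_\eta(\lm_0)^q\leq4r_1^2v_\eta(\lm_1)^q\leq K$, uniformly in $\eta$. Therefore $h(\lm_0)<\infty$, and $\lm_0\in\rho(T)$ by Lemma~\ref{lem.L2}.
\end{proof}

Theorem~\ref{thm.support} does not extend to norm limits of polynomials, as the following example from \cite{HL} shows.

\begin{example}[Spectrum outside the support]\label{ex.annulus}
Let $F$ be the distribution function of the semicircle law, and put $u:=\exp(2\pi\ii F(s_1))$ and $a:=|s_2|^{1/4}$. Then $u$ is a Haar unitary which is free from $a$, and $ua$ belongs to the $C^*$-algebra generated by $s_1,s_2$. The inverse of $a$ is unbounded, so $0\in\sigma(ua)$. But $\tau(a^{-2})<\infty$, and by \cite[Thm.~4.4]{HL} the Brown measure of $ua$ is supported in the annulus $\tau(a^{-2})^{-1/2}\leq|\lm|\leq\tau(a^2)^{1/2}$.
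\end{example}

\section{Proof of spectral convergence}\label{sec:proof}

The proof of Theorem~\ref{thm.conv} is prepared by four lemmas. We write $X^N:=(X_1^N,\dots,X_d^N)$ and, for a pencil $L(x)$ of size $n$ and $\eta>0$,
\[
\Phi_\eta^N:=\frac1N\log\det\big(L(X^N)^*L(X^N)+\eta^2\big).
\]

\begin{lemma}\label{lem.local}
There are $c,K>0$, depending only on $n$, $d$ and an upper bound for the norms $\|A_j\|$, such that for each $\eta\in[\frac12N^{-1/4},2]$,
\[
\P\big(|\Phi_\eta^N-\Phi_\eta|>KN^{-1/2}\big)\leq2\exp(-cN^{1/2}).
\]
\end{lemma}

\begin{proof}
By \cite[Thm.~5.7]{HT}, for all $\eta>0$,
\[
\Big\|\E\,\Big(\id\otimes\frac1N\Tr\Big)\big((\ii\eta-H(X^N))^{-1}\big)-G\Big\|\leq\frac{K(1+\eta)^2}{N^2\eta^7}.
\]
In view of \eqref{eq.blocks} and its analogue for matrices, a bound of the same form holds for $|\partial_\eta(\E\Phi_\eta^N-\Phi_\eta)|$. The difference $\E\Phi_\eta^N-\Phi_\eta$ tends to $0$ as $\eta\to\infty$. Integration gives $|\E\Phi_\eta^N-\Phi_\eta|\leq KN^{-2}\eta^{-6}\leq KN^{-1/2}$ in the stated range.

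Next, $\Phi_\eta^N=N^{-1}\Tr f(H(X^N))$, where $f(t):=\frac12\log(t^2+\eta^2)$ has Lipschitz constant $1/(2\eta)$. By the Hoffman--Wielandt inequality, $\Phi_\eta^N$ is a Lipschitz function, with constant $K/(N\eta)$, of the independent standard Gaussian variables that define $X^N$. Gaussian concentration yields $\P(|\Phi_\eta^N-\E\Phi_\eta^N|>N^{-1/2})\leq2\exp(-cN\eta^2)$.
\end{proof}

The second lemma shows that an arbitrary perturbation of an irreducible pencil can be produced by bordering its arguments.

\begin{lemma}\label{lem.border}
Let $L(x)=I+\sum_jA_jx_j$, where the tuple $(A_1,\dots,A_d)$ is irreducible and not zero. There is a constant $K_1$ with the following property. Let $Y$ be a tuple of $N'\times N'$ matrices, let $Z\in M_n(\C)\otimes M_{N'}(\C)$ satisfy $\|Z\|\leq1$, and let $N\geq N'+K_1\rank Z$. Then there is a tuple $X$ of complex $N\times N$ matrices, with upper left corners $Y$ and all other entries of modulus at most $K_1$, such that
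\[
\det L(X)=\det(L(Y)+Z).
\]
\end{lemma}

\begin{proof}
By Burnside's theorem, the products $A_w$ with $|w|\geq1$ span $M_n(\C)$. Hence so do those with $|w|\geq2$. Fix an expression of each matrix unit $E_{ab}$ as a linear combination of the latter. By the singular value decomposition, $Z$ is a sum of $n^2\rank Z$ terms $E_{ab}\otimes uv^*$ with $\|u\|,\|v\|\leq1$. So $Z$ is a sum of at most $K\rank Z$ terms
\begin{equation}\label{eq.term}
(-1)^lA_{j_0}A_{j_1}\cdots A_{j_l}\otimes uv^*,\qquad1\leq l\leq K,\quad\|u\|,\|v\|\leq K.
\end{equation}

Start from $X_j:=Y_j\oplus0$. To each term \eqref{eq.term}, assign $l$ standard basis vectors $f_1,\dots,f_l$ of $\C^N\ominus\C^{N'}$, using different vectors for different terms. This is possible if $K_1\geq K^2$. Add $uf_1^*$ to $X_{j_0}$, add $f_if_{i+1}^*$ to $X_{j_i}$ for $1\leq i<l$, and add $f_lv^*$ to $X_{j_l}$.

The lower right corner of $L(X)$ is then a direct sum of an identity matrix and of one block $I+\sum_{1\leq i<l}A_{j_i}\otimes f_if_{i+1}^*$ for each term. Such a block has determinant $1$, and the $(1,l)$ entry of its inverse is $(-1)^{l-1}A_{j_1}\cdots A_{j_{l-1}}$. Its contribution to the Schur complement is therefore \eqref{eq.term}, so the Schur complement equals $L(Y)+Z$.
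\end{proof}

The matrices in Lemma~\ref{lem.border} are not Hermitian. For this reason we allow a complex point in the next lemma.

\begin{lemma}\label{lem.CW}
Let $f$ be a complex polynomial of degree at most $q\geq1$ in $l$ variables, and let $g$ be a standard Gaussian vector in $\R^l$. Then, for all $z\in\C^l$ and $\delta>0$,
\[
\P\Big(|f(g)|<\Big(\frac{\delta}{\sqrt{l+1}\,(1+\|z\|_\infty)}\Big)^q|f(z)|\Big)\leq Kq\delta,
\]
where $K$ is an absolute constant.
\end{lemma}

\begin{proof}
The orthonormal Hermite polynomials satisfy $\sqrt{k+1}\,h_{k+1}(t)=th_k(t)-\sqrt k\,h_{k-1}(t)$, so $|h_k(t)|\leq(1+|t|)^k$ for $t\in\C$. The Hermite expansion of $f$ has at most $(l+1)^q$ terms. By the Cauchy--Schwarz inequality,
\[
|f(z)|\leq(l+1)^{q/2}(1+\|z\|_\infty)^q\,(\E|f(g)|^2)^{1/2}.
\]
The Carbery--Wright inequality \cite[Thm.~8]{CW} states that a real polynomial $f_0$ of degree at most $q$ satisfies $\P\big(|f_0(g)|<\delta^q(\E f_0(g)^2)^{1/2}\big)\leq Kq\delta$. We apply it to whichever of $\Re f$, $\Im f$ on $\R^l$ has the larger second moment.
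\end{proof}

\begin{lemma}\label{lem.det}
Let $L(x)$ be a pencil with $L(0)$ invertible. Then, almost surely,
\[
\frac1N\log|\det L(X^N)|\longrightarrow\tau_n(\log|L(s)|),\qquad N\to\infty.
\]
\end{lemma}

\begin{proof}
Multiplying $L$ by a constant invertible matrix changes both sides by the same amount, and both sides are additive over the diagonal blocks of a block triangular pencil. So we may assume that $L(0)=I$ and that $(A_1,\dots,A_d)$ is irreducible. We may also assume that this tuple is not zero.

For $t\in[0,1]$, let $\varphi_\eta(t)$ and $\Phi_\eta(t)$ refer to the pencil $L(tx)$. By Lemma~\ref{lem.Dyson}~iv) and Dini's theorem, $\max_t\varphi_\eta(t)\to0$ as $\eta\downarrow0$. This maximum is semialgebraic in $\eta$, so it is at most $K\eta^\alpha$ for some $\alpha\in(0,1]$. By \eqref{eq.blocks},
\begin{equation}\label{eq.uniform}
0\leq\Phi_\eta(t)-\Phi_0(t)\leq K\eta^\alpha,\qquad t\in[0,1],\quad0<\eta\leq2.
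\end{equation}
In particular, $\Phi_0(t)$ is continuous in $t$. We put
\[
\eta:=N^{-1/4},\qquad k:=\lceil N^{1-\alpha/8}\rceil,\qquad N':=N-k,\qquad t:=\sqrt{N'/N},
\]
and consider only large $N$.

Since $\frac2N\log|\det L(X^N)|\leq\Phi_\eta^N$, Lemma~\ref{lem.local}, \eqref{eq.uniform} and the Borel--Cantelli lemma give $\limsup\frac2N\log|\det L(X^N)|\leq\Phi_0(1)$ almost surely.

For the lower bound, let $Y$ be the tuple of upper left $N'\times N'$ corners of $X^N$. It has the law of $tX^{N'}$. Let $y_i$ be the singular values of $L(Y)$ and $\Psi_\eta:=\frac1{N'}\sum_i\log(y_i^2+\eta^2)$. By Lemma~\ref{lem.local} for the pencil $L(tx)$ and by \eqref{eq.uniform}, outside an event of probability at most $4\exp(-cN^{1/2})$ we have
\begin{equation}\label{eq.good}
|\Psi_\eta-\Phi_0(t)|+|\Psi_{2\eta}-\Phi_0(t)|\leq KN^{-\alpha/4}.
\end{equation}
Fix $Y$ satisfying \eqref{eq.good}. For $y\geq0$,
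\[
1\leq\frac{y^2+\eta^2}{\max\{y,\eta\}^2}\leq\frac{y^2+4\eta^2}{y^2+\eta^2},
\]
and the last quotient is at least $5/2$ if $y\leq\eta$. Taking logarithms and summing over the $y_i$, we obtain
\begin{equation}\label{eq.count}
\begin{gathered}
\#\{i:y_i<\eta\}\leq KN^{1-\alpha/4},\\
\frac2{N'}\sum_i\log\max\{y_i,\eta\}\geq2\Psi_\eta-\Psi_{2\eta}\geq\Phi_0(t)-KN^{-\alpha/4}.
\end{gathered}
\end{equation}
Let $Z$ be the perturbation of $L(Y)$ that raises all singular values below $\eta$ to $\eta$ and keeps the singular vectors. Then $\|Z\|\leq1$ and $K_1\rank Z\leq k$. Lemma~\ref{lem.border} provides a tuple $X$ of size $N$ with corners $Y$ and
\begin{equation}\label{eq.best}
|\det L(X)|=\prod_i\max\{y_i,\eta\}.
\end{equation}

The entries of $X^N$ outside the corners are linear functions of a standard Gaussian vector $g\in\R^l$, $l\leq dN^2$, which is independent of $Y$. They occupy $nk$ rows and $nk$ columns of $L(X^N)$. Hence $f(g):=\det L(X^N)$ is a polynomial of degree at most $q:=2nk$. The Hermitian matrices span all matrices over $\C$, so $\det L(X)=f(z)$ for some $z\in\C^l$ with $\|z\|_\infty\leq K_1\sqrt{2N}$. For large $N$ we have $\sqrt{l+1}\,(1+\|z\|_\infty)\leq N^2$. By Lemma~\ref{lem.CW} with $\delta:=N^{-4}$, the inequality
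\[
|\det L(X^N)|\geq N^{-12nk}\,|\det L(X)|
\]
fails with conditional probability at most $KN^{-3}$. All exceptional probabilities are summable in $N$. Since $k\log N=o(N)$ and $t\to1$, \eqref{eq.count} and \eqref{eq.best} give $\liminf\frac2N\log|\det L(X^N)|\geq\Phi_0(1)$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm.conv}}]
By \cite[Thms.~7.1, 9.1]{HT}, almost surely $\|P(X^N)\|\to\|P(s)\|$ for all polynomials $P$ with matrix coefficients. We work on this event. In particular, the norms $\|T_N\|$ are bounded.

Claim i): For $\lm\notin\sigma(p(0))$, the matrix $L_\lm(0)$ is invertible. By Lemma~\ref{lem.det}, \eqref{eq.lin} and \eqref{eq.lin.det}, almost surely
\begin{equation}\label{eq.potentials}
\frac1{mN}\log|\det(T_N-\lm)|\longrightarrow\frac1m\tau_m(\log|T-\lm|).
\end{equation}
By Fubini's theorem, almost surely \eqref{eq.potentials} holds for almost all $\lm$. The functions on the left are logarithmic potentials of probability measures on a fixed disc, so they are bounded in $L^2_{\rm loc}(\C)$. Hence \eqref{eq.potentials} holds in $L^1_{\rm loc}(\C)$, and the claim follows by applying the Laplacian.

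Claims ii) and iii): The former is the case $\varepsilon_N=\varepsilon=0$ of the latter. Put $\gamma_N(\lm):=\|(T_N-\lm)^{-1}\|^{-1}$ and $\gamma(\lm):=\|(T-\lm)^{-1}\|^{-1}$. These are the minima of the spectra of $|T_N-\lm|$ and $|T-\lm|$. Norm convergence for $P:=K-(p-\lm)^*(p-\lm)$, with $K$ large, gives $\gamma_N(\lm)\to\gamma(\lm)$. The convergence is locally uniform because all these functions are $1$-Lipschitz. The sets $\Sigma_{\varepsilon_N}(T_N)=\{\gamma_N\leq\varepsilon_N\}$ are uniformly bounded, so they eventually lie in any given neighbourhood of $\Sigma_\varepsilon(T)=\{\gamma\leq\varepsilon\}$.

By compactness of $\Sigma_\varepsilon(T)$, it remains to show that each disc $B_r(\lm)$ with $\lm\in\Sigma_\varepsilon(T)$ meets $\Sigma_{\varepsilon_N}(T_N)$ for all large $N$. For $\varepsilon>0$ we argue as in \cite[Thm.~2.1]{BS}. The resolvent norm of the bounded operator $T$ is subharmonic and not constant on any open subset of $\rho(T)$, \cf~\cite[Cor.~3.3]{BS}. So the disc contains a point $\lm'$ with $\gamma(\lm')<\varepsilon$, and $\gamma_N(\lm')\leq\varepsilon_N$ for large $N$. For $\varepsilon=0$, Theorem~\ref{thm.support} gives $\mu_T(B_r(\lm))>0$. By claim i), the disc contains an eigenvalue of $T_N$ for all large $N$.
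\end{proof}

\end{document}
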